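\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\step}[2]{\medbreak\noindent{\bf Step #1:} \emph{#2}\par\nopagebreak\smallskip}

\title{A first-order phase transition driven by depletion\\ in a finite mixture of hard discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider hard discs of finitely many sizes in the Euclidean plane, whose only interaction is that they cannot overlap. For suitable radii and activities we prove a first-order phase transition: the area fraction of one species jumps from almost zero to almost close packing. The smallest discs form a bath, which induces a depletion attraction between all the others. Intermediate sizes reshape this attraction so that a grain boundary costs much less than a free surface. A variational argument then gives phase coexistence, with no need to control correlations in the dense phase.
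\end{abstract}

\section{Introduction: hard-disc mixtures and their pressure}

Throw discs of several sizes at random in the plane, and forbid them to overlap. There is no energy in this system and no temperature. Still, large discs which gather leave more room to the small ones, and so they attract each other. Can this effect alone split the system into two phases?

We show that it can. We first recall the history of the question and explain our approach, and then state the result.

\subsection{The origin of the problem: a short heuristic}

The attraction just described is the \emph{depletion interaction} of Asakura and Oosawa~\cite{AO}. Whether it can demix hard spheres has long been discussed in the physics literature. The Percus--Yevick approximation says that it cannot~\cite{LR}. Later approximations and simulations say that it can, in three dimensions~\cite{BH,DRE} and in two~\cite{BK}.

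To our knowledge, no phase transition has been proved for hard spheres in a Euclidean space, with one size or with finitely many. The closest theorems change the exclusion rule, the shape or the space. They concern the non-additive Widom--Rowlinson mixture~\cite{Ru71}, lattice mixtures~\cite{FL,He}, interlocking tiles~\cite{BLRW} and, recently, discs in the hyperbolic plane~\cite{BMP}. Other continuum transitions use many-body forces~\cite{LMP,DR}, a potential tied to a grid~\cite{HJLP}, or a radial potential with an infinite tail~\cite{OAI}. For the range of known uniqueness see~\cite{GJM}, and for rigorous work on colloid mixtures see~\cite{JT,FZ}.

Our starting point is an idea of Fradon, Kern, R\oe lly and Zass~\cite{FKRZ}. They integrate out an ideal bath of small spheres. For a small size ratio the result is a pair interaction, and as the bath activity grows the large spheres concentrate on its minimisers, which they relate to contact numbers. Thus the bath activity acts as an inverse temperature for sticky spheres.

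Sticky discs at low temperature should condense into a crystal. The obstacle is that crystals come in a continuum of positions and orientations. A Peierls argument would fill a void with a crystal, but a generic grain boundary costs as much as two free surfaces~\cite{FKS}, so nothing is gained. We remove this obstacle with four kinds of discs. In order of decreasing size, they are:
\begin{itemize}
\item \emph{colloids}, with enough different radii to join any two crystals by an almost complete triangulation;
\item \emph{linkers}, which bind two nearby colloids with a strength almost independent of their radii;
\item \emph{beads}, whose radii fit the cusp between a linker and a colloid and no other cusp, so that this bond dominates all the others;
\item the \emph{bath}, which makes all the other discs sticky.
\end{itemize}

\subsection{The mathematical model}

Let $\mathcal R\subset(0,\infty)$ be finite. A disc $x$ has a centre $c_x\in\R^2$ and a radius $r_x\in\mathcal R$. We write $\gap(x,y)=|c_x-c_y|-r_x-r_y$, and call a configuration \emph{admissible} if all its gaps are non-negative. Given activities $\mathbf z=(z_r)_{r\in\mathcal R}$, the pressure is
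\[
p(\mathbf z)=\lim_{L\to\infty}\frac1{L^2}\log\sum_{n\ge0}\frac1{n!}\int_{([0,L]^2\times\mathcal R)^n}
\mathbf 1\{x_1,\dots,x_n\text{ admissible}\}\prod_{k=1}^n z_{r_{x_k}}\,dx_k .
\]
Under a \emph{Gibbs measure}, the discs centred in a bounded set, given the other discs, form a Poisson process with intensities $\mathbf z$ conditioned on admissibility.

\begin{theorem}\label{main}
For every $\eps\in(0,1/4)$ there are a finite set of radii $\mathcal R\ni1$ and positive activities $\mathbf z$ at which $p$ is not differentiable in $z_1$. At these activities there are two translation-invariant Gibbs measures. The discs of radius $1$ cover a fraction less than $\eps$ of the plane under the first, and more than $\pi/\sqrt{12}-\eps$ under the second.
\end{theorem}

\begin{remark}
The number of radii is very large. We prove nothing about one or two sizes, nor about long-range order in the dense phase.
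\end{remark}

In Section~\ref{sec:design} we integrate out the bath, choose the other radii, and write the resulting energy as a sum of local non-negative terms. Section~\ref{sec:coex} treats the regime of high bath activity and proves the theorem.

\section{Shaping the depletion interaction between colloids}\label{sec:design}

Throughout, $C$ and $c$ denote positive absolute constants. We choose a small $\theta>0$, then large parameters $T,W,J,H$ in this order, and last the bath radius $b$. All the other radii are fixed together with $J$. Constants $C_J$ and $C_H$ may depend on all choices up to $J$ and $H$, respectively. The symbol $o(1)$ refers to $b\to0$ and is uniform in the configurations.

\subsection{Integrating out the bath: a contact energy}

Fix a finite set of radii containing $1$, and a real \emph{cost} $\mu(r)$ for each of them. We add the bath radius $b$ and set
\[
z_b=b^{-7/4},\qquad \beta=\tfrac43(2b)^{3/2}z_b,\qquad g(r,r')=\sqrt{\frac{2rr'}{r+r'}} .
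\]
Note that $\beta$ is of order $b^{-1/4}$, so that $\log(1/b)=o(\beta)$. From now on $\omega$ denotes an admissible configuration without bath discs, and $N(\omega)$ is its number of unit discs. Its energy is
\begin{equation}\label{energy}
E(\omega)=\sum_{x\in\omega}\mu(r_x)-\sum_{\{x,y\}\subset\omega}v(x,y),\qquad
v(x,y)=g(r_x,r_y)\Big(1-\frac{\gap(x,y)}{2b}\Big)_+^{3/2}.
\end{equation}

\begin{proposition}\label{bath}
There are activities $\mathbf z(s)$, $s\in\R$, with $z_1(s)=z_1(0)e^{\beta s}$ and the others constant, such that integrating out the bath in $[0,L]^2$ gives $\omega$ the weight
\[
\exp\Big(-\beta E(\omega)+\beta sN(\omega)+\sum_\square R_\square(\omega)+O_b(L)\Big),
\]
up to a factor independent of $\omega$ and $s$. The sum runs over the squares of the unit grid, and $R_\square$ is covariant under $\Z^2$. Moreover $|R_\square|=o(\beta)$, and $R_\square$ changes by at most $o(\beta)e^{-D}$ if $\omega$ is modified at distance at least $D$ from $\square$.
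\end{proposition}

\begin{proof}
Bath centres must avoid the zones $B(c_x,r_x+b)$, $x\in\omega$. Since $z_bb^2\to0$, the Mayer series of the bath converges in every region~\cite[Chapter 4]{Ru69}. Its Ursell functions $\phi_n$ vanish unless the $n$ bath discs form a connected set, and $\int|\phi_n|\,dy_2\cdots dy_n\le n^{n-2}(4\pi b^2)^{n-1}$. Up to $O_b(L)$, the presence of $\omega$ changes the logarithm of the partition function of the bath by
\[
-\sum_{n\ge1}\frac{z_b^n}{n!}\int\phi_n(y_1,\dots,y_n)\,\mathbf 1\{m\ge1\}\,dy,
\]
where $m$ is the number of zones which contain some $y_k$. Write $\mathbf 1\{m\ge1\}=m-(m-1)_+$. The term $m$ gives a sum of one-body terms. We choose the activities so as to replace them by $-\beta\mu(r_x)+\beta s\mathbf 1\{r_x=1\}$.

Consider next $(m-1)_+$ for $n=1$. As in \cite[Section 3.1]{FKRZ}, no three zones meet when $b$ is small, so we get $z_b$ times the sum of the areas of their pairwise overlaps. A lens of depth $d=2b-\gap(x,y)$ has area $\frac43g(r_x,r_y)d^{3/2}(1+o(1))$. This contributes $\beta v(x,y)+o(\beta)$.

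For $n\ge2$, assign each term to the square containing $y_1$. If $m\ge2$, then $y_1$ lies within $2bn$ of two discs of $\omega$. For a given pair this confines $y_1$ to an area $O(n^2b^{3/2})$, and a square is concerned by $O(n^4)$ pairs. The term of order $n$ is thus $O(\beta n^6(Cb^{1/4})^{n-1})$. It depends only on discs within distance $O(1+bn)$ of the square. Summing over $n$ gives both bounds.
\end{proof}

\subsection{Colloids: an inexpensive junction between two crystals}

A \emph{crystal} is a triangular lattice of spacing $2$, in any position and orientation. We use three results on circle packings.
\begin{itemize}
\item A recurrent triangulation of the plane with bounded degrees is the contact graph of a locally finite packing whose discs and interstices fill the plane~\cite{HS}.
\item This packing is unique up to similarity~\cite{Sch}.
\item If a disc is surrounded by $n$ generations of the hexagonal pattern, the ratios of its radius to those of its neighbours tend to $1$ as $n\to\infty$, uniformly in the packing~\cite{RS}.
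\end{itemize}

In the lattice $\Z[e^{i\pi/3}]$, draw the periodic path with steps $1,1,e^{i\pi/3}$. Its period is $\zeta=2+e^{i\pi/3}$. Glue the part of the lattice above this path to a mirror copy of itself, along the path. The resulting triangulation has degrees $4,6,8$ and quadratic growth, so it is recurrent. Let $\mathcal P$ be its packing.

By uniqueness, the shift by $\zeta$ acts on $\mathcal P$ as a direct similarity. It fixes no cell of the triangulation, hence no point, so it is a translation. We normalise this translation to be $2|\zeta|\in\R$. Far from the path, $\mathcal P$ is locally close to a hexagonal packing, whose scale and orientation are determined by the period. Therefore, in horizontal bands of any fixed width far out on the two sides, $\mathcal P$ is arbitrarily close to unit discs centred on translates of $2e^{\mp i\arg\zeta}\Z[e^{i\pi/3}]$. These two crystals differ by the angle $\vartheta=2\arg\zeta$. Since $2\cos\vartheta=11/7$ is not an algebraic integer, $\vartheta/\pi$ is irrational.

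In particular, the radii of $\mathcal P$ lie in some interval $[2a_-,a_+]\ni1$ with $a_->0$. Let $\eps_0$ be a small absolute constant, subject to finitely many geometric conditions below. Set
\[
\lambda=\eps_0a_-,\qquad \delta=1/\lceil 20/\lambda\rceil,\qquad \cA=\delta\Z\cap[a_-,a_+].
\]
A \emph{colloid} is a disc with radius in $\cA$. Two colloids are \emph{neighbours} if their gap is at most $3\lambda$. For small $\eps_0$ the segments joining neighbours form a plane graph, and a unit colloid has at most six unit neighbours. Indeed, both facts hold for exact contacts and persist by compactness.

A \emph{triangle} of a plane graph is a face which is an open triangle with three vertices. A colloid is \emph{interior} if triangles fill a neighbourhood of its centre. It is \emph{regular} if, in addition, its gaps to its neighbours are at most $\lambda/2$.

\begin{lemma}\label{junction}
For every $\theta>0$ and all large $T$ the following holds. Given two crystals $\mathcal L,\mathcal L'$ and a line, there is a configuration of colloids with all gaps at least $\delta$ such that:
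\begin{itemize}
\item beyond distance $T$ from the line, it consists of discs of radius $1-\delta$ centred on $\mathcal L$ on one side and on $\mathcal L'$ on the other;
\item for every $W$, each ball of radius $W$ contains at most $\theta^2W+T$ centres of irregular colloids.
\end{itemize}
\end{lemma}

\begin{proof}
(i) \emph{Small angles.} Discs of radius $1-\delta$ on a crystal remain regular, with gaps at least $\delta$, if neighbours are displaced relative to each other by at most $\delta$. By linear interpolation, two translates of a crystal can thus be joined across a strip of width $C$, with no irregular colloid.

Suppose now that the angle between the crystals is at most $1/\ell$, with $\ell$ large. Cut the strip into boxes of length $\ell$. On each box the crystals differ by a displacement of size at most $C$ and gradient at most $1/\ell$, which we interpolate in the same way. We delete the colloids near the seams between boxes. This leaves at most $C$ irregular colloids per box.

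(ii) \emph{The angle $\vartheta$.} Replace each radius $r$ of $\mathcal P$ by an element of $\cA\cap[r-2\delta,r-\delta]$. In a distant band on each side, switch to discs of radius $1-\delta$ on the approximating crystal. All gaps between neighbours then lie in $[\delta,5\delta]$. By (i), we may also prescribe the positions of both crystals. Rotations by multiples of $\pi/3$ preserve both orientations, so this junction is available along six directions. We follow the given line by a zigzag of segments of length $\ell'$ in two adjacent directions, and delete the colloids near its corners. This leaves at most $C$ irregular colloids per corner.

(iii) \emph{General angles.} Take $\ell=C/\theta^2$. Choose $n$ such that $0,\vartheta,\dots,n\vartheta$ are $1/\ell$-dense modulo $2\pi$, and take $\ell'=Cn/\theta^2$. It suffices to place side by side at most $n$ junctions of the second kind and one of the first.
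\end{proof}

\subsection{Linkers and beads: a selective bond}

A \emph{linker} is a disc of radius $\rho_0=\lambda$. The \emph{beads} come in finitely many levels $j\ge1$. Those of level $j$ have radii in $[\rho_j,(1+\eps_0)\rho_j]$, where $\rho_j\le\eps_0\rho_{j-1}$. Linkers have level $0$ and colloids level $-1$. A \emph{wall} for a disc is any disc with a smaller level number.

Let two walls have curvatures $\alpha,\alpha'$ and centres at distance $d$. Put
\[
\Sigma=\alpha+\alpha',\qquad u=\tfrac14\alpha\alpha'\big(d^2-(1/\alpha+1/\alpha')^2\big)\ge0 .
\]
If two discs of curvatures $\kappa,\kappa'$ are tangent to each other and to both walls, then
\begin{equation}\label{descartes}
(\kappa-\kappa')^2+u(\kappa+\kappa')^2-2\Sigma(\kappa+\kappa')+\frac{(\alpha-\alpha')^2}{1+u}=0 .
\end{equation}
This is a classical extension of Descartes' theorem. Indeed, circles are unit vectors in Minkowski space, and curvature is the product with a null vector, see~\cite{LMW}. The vector $\mathbf k$ of the four curvatures therefore satisfies $\mathbf k^{\mathsf T}G^{-1}\mathbf k=0$, where $G$ is the Gram matrix. Here $G$ has $1$ on the diagonal, $-1-2u$ for the pair of walls and $-1$ elsewhere, which gives \eqref{descartes}.

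Each level of beads is dedicated to one radius $a\in\cA$. Put $\Sigma_a=1/a+1/\lambda$. The level is a union of \emph{groups}, and the group with parameter $t>0$ consists of the twenty curvatures
\begin{equation}\label{pappus}
\kappa_n(t)=\Sigma_a(t+n)^2-\frac1{a+\lambda},\qquad n=1,\dots,20 .
\end{equation}
They form a Pappus chain in the cusp between a linker and a tangent colloid of radius $a$. After inversion at the point of tangency, such discs become equal discs in a strip, and $t+n$ is their position in units of their diameter. We require the parameters of a level to differ by more than $21$. We also require them to be algebraically independent over the field $K$ generated by the radii of all earlier levels.

A bead of radius $r$ has cost $\mu(r)=\frac{15}4\sqrt r$. Consider $m$ beads of level $j$ in a row, each tangent to the next and to two walls. Their costs, minus $g$ for each of these contacts, add up to
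\begin{equation}\label{chain}
\sqrt{\rho_j}\,\big(1-(2\sqrt2-\tfrac{11}4)m+O(\eps_0m)\big),\qquad 2\sqrt2-\tfrac{11}4=0.0784\dots
\end{equation}
For small $\eps_0$ this is positive for $m\le12$, and it decreases whenever the row is extended by one bead. For a complete group in its cusp it equals $-\gamma$, where $\frac12\sqrt{\rho_j}\le\gamma\le\sqrt{\rho_j}$.

If $\rho_j$ is small, level $j$ has room for $c\rho_j^{-1/2}$ groups. Each level can therefore supply a total $\sum\gamma\ge c$, in small increments. Define
\[
J_a=g(a,\lambda)+2\sum_{\text{groups dedicated to }a}\gamma,\qquad J=J_1 .
\]
With finitely many levels we can make $J$ as large as we wish, with $|J_a-J|\le1$ for all $a\in\cA$. The remaining costs are
\[
\mu(\lambda)=\tfrac32J,\qquad \mu(1)=3J+3,\qquad \mu(a)=3J+\Gamma\quad(a\in\cA\setminus\{1\}),
\]
where $\Gamma$ is a large absolute constant.

\begin{lemma}\label{selective}
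Suppose that $13$ beads, from one level dedicated to $a$, form a row in which each is tangent to the next and to the same two walls. Then the walls are a linker and a colloid of radius $a$, and they are tangent. The beads are consecutive members of one group.
\end{lemma}

\begin{proof}
By \eqref{descartes}, all curvatures in the row are algebraic over $K(u,\kappa)$, where $\kappa$ is the first one. So at most two groups occur. The centres are ordered along a branch of a hyperbola or a line, on which the radius increases strictly away from the axis of the walls. Hence seven successive curvatures are strictly monotone. Groups occupy disjoint intervals, so four successive ones, $k_i=\kappa_{n_i}(t)$, belong to the same group.

The numbers $k_1$ and $k_3$ are the two roots of \eqref{descartes} for $\kappa=k_2$. Therefore
\begin{equation}\label{vieta}
k_1-2k_2+k_3+u(k_1+2k_2+k_3)=2\Sigma .
\end{equation}
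Thus $u\in K(t)$, and our equations are identities between rational functions of $t$. If $n_1+n_3\ne2n_2$, then $u$ has degree $-1$. The second term of \eqref{descartes} then has degree $3$ and the others have degree at most $2$, which is impossible. The same argument applies to $n_2,n_3,n_4$. So the $n_i$ form an arithmetic progression with a step $k$, where $1\le|k|\le6$, and \eqref{vieta} gives
\[
u(k_1+2k_2+k_3)=2(\Sigma-k^2\Sigma_a)=u(k_2+2k_3+k_4).
\]
By monotonicity, $u=0$ and $\Sigma=k^2\Sigma_a$.

Two colloids have $\Sigma<\Sigma_a$. Two linkers have $\Sigma_a<\Sigma<2\Sigma_a$. If one wall is a bead, then $\Sigma>36\Sigma_a$. A linker and a colloid of radius $a'$ have $\Sigma=\Sigma_{a'}<2\Sigma_a$. Hence only this last case occurs, with $a'=a$. For these walls the roots of \eqref{descartes} at $\kappa_n(t)$ are $\kappa_{n\pm1}(t)$. Since $\kappa_0(t)$ and $\kappa_{21}(t)$ are not curvatures of beads, the row stays in the group.
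\end{proof}

We say that two discs \emph{touch} if their gap is at most $2b$. A \emph{dressing} of a pair of colloids consists of two linkers, each touching both colloids, together with the following beads. Each of the four linker--colloid contacts carries, in both of its cusps, the complete row of every group dedicated to the radius of that colloid.

Every pair with gap at most $\lambda$ has a dressing with exact tangencies. It lies within $C\sqrt\lambda$ of the narrowest point of the gap. For small $\eps_0$ it therefore stays away from all other colloids and from the dressings of all other pairs.

\subsection{A local form of the energy}

For the part of the energy proportional to $J$ we use a discrete Gauss--Bonnet formula, as De Luca and Friesecke do for sticky discs~\cite{DF}.

\begin{proposition}\label{local}
Let $J$ be large and $b$ small. One can attach to each disc $x\in\omega$ a number $e_x=e^0_x+e^1_x$, where
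\[
e_x^0\ge0,\qquad e_x^1=\tfrac12\sum_{y\text{ touching }x}\big(g(r_x,r_y)-v(x,y)\big)\ge0,
\]
such that $E(\omega)=\sum_xe_x$ for finite $\omega$. It depends only on the discs within distance $C$ of $x$, and is covariant under $\nu\Z^2$ for an absolute integer $\nu$. Call $x$ \emph{perfect} if $e^0_x=0$. Then:
\begin{itemize}
\item[(i)] $e_x\le C_J$, and $e_x\ge1/C_J$ if $x$ is not perfect.
\item[(ii)] If a colloid is not interior, then $e\ge J/2$ for it or for one of its neighbours.
\item[(iii)] A perfect colloid has radius $1$ and touches six unit colloids, and these six pairs are dressed. Where all discs are perfect, all linkers and beads belong to these dressings.
\item[(iv)] Suppose that all linkers and beads near $x$ belong to dressings. Then $e_x^0=0$ if $x$ is a linker or a bead, and $e^0_x\le CJ$ if $x$ is a colloid. For an interior colloid whose pairs are all dressed, $e^0_x\le C$. A colloid as described in (iii) is perfect.
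\end{itemize}
\end{proposition}

\begin{proof}
The terms $e^1_x$ allow us to replace $v$ by $g$ for every touching pair. We distribute the remaining energy from the small discs to the large ones. Each disc pays its own cost, and is credited with its contacts with walls.

\smallskip\noindent\emph{Beads.} Rescale a bead to unit size and let $\eps_0\to0$. Its walls become half-planes and the beads of its level become unit discs. By compactness, the following holds for small $\eps_0$ and $b$. A bead touches at most two walls and at most six beads of its level. If it touches a wall, it touches at most four beads of its level. Call it \emph{wedged} if it touches two walls. Near a wedged bead these walls bound a strip of width close to one diameter, in which the beads of its level lie in single file and touch no other wall.

A contact between a wedged and an unwedged bead of the same level is credited to the latter. A contact between two unwedged beads of the same level is shared equally. An unwedged bead thus receives at most $(2+\sqrt2+O(\eps_0))\sqrt{\rho_j}$, which is less than its cost. The difference is its $e^0$.

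Touching wedged beads of the same level form rows, whose energy is \eqref{chain}. If a row has at most $12$ beads, they share this positive energy. Call the other rows \emph{long}. There are finitely many radii, so by compactness Lemma~\ref{selective} applies to touching discs for small $b$, except that the walls have gap $o(1)$ instead of $0$. A long row is therefore part of one group, and has energy at least $-\gamma$. We pass this energy to its linker, and set $e^0=0$ for its beads. Every long row contains the bead $n=10$, and at most two beads of a given radius touch two given walls. So two walls hold at most two long rows of each group.

\smallskip\noindent\emph{Linkers.} Say that a linker is \emph{attached} to a colloid if their gap is at most a small fixed $\sigma>0$. For small $b$ this includes all the cases above. A linker thus receives at most $J_a$ from each attached colloid of radius $a$. By compactness again, a linker is attached to at most two colloids, and at most two linkers are attached to both colloids of a pair. Call such linkers \emph{bridges}. Two bridges can touch only if they belong to the same pair, and the colloids of this pair do not touch.

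Contacts between linkers are credited to those which are not bridges, when there are any. Such a linker keeps $e^0\ge\frac32J-(J+1)-6>0$. Bridges get $e^0=0$, and pass their energy, with their mutual contact, to their pair.

Let $-B_{xy}$ be the energy thus collected by two neighbours $x,y$, including their own contact. Then $B_{xy}\le J+C$ always, and $B_{xy}\ge J-C$ for a dressed pair. For two unit colloids $B_{xy}\le J+1$, since $g(\lambda,\lambda)<1=g(1,1)$. Equality holds exactly when they touch and are dressed.

\smallskip\noindent\emph{Colloids.} Let $\ell_0$ be twice the largest possible distance between the centres of neighbours. Add \emph{virtual} edges of length at most $\ell_0$ to the neighbour graph, until it is a maximal plane graph with straight edges of such lengths. This can be done by a local rule. Take a grid so fine that a cell contains at most one colloid centre, and an integer $\nu>10\ell_0$. Classify the candidate edges by their pair of cells modulo $\nu\Z^2$, and treat these finitely many classes in turn.

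Consider a corner of angle $\varphi<\pi$ between consecutive edges $xy$ and $xy'$, with $|c_y-c_{y'}|\le\ell_0$. It is the corner of a triangle. Indeed, if the convex hull of $x,y,y'$ contained other vertices, the one farthest from the line $yy'$ could be joined to $x$. As it contains none, no edge crosses $yy'$, and so $yy'$ is an edge. In particular this applies if $\varphi<\pi/3$, and also if $\varphi<\pi$ and neither edge is virtual. Define
\[
\tau_x=\tfrac12\#\{\text{virtual edges at }x\}+\sum_{\text{corners at $x$ not of a triangle}}\Big(\frac{3\varphi}{2\pi}-\frac12\Big)\ \ge0,
\]
with $\tau_x=3$ for an isolated vertex. The same summand adds up to zero over the corners of a triangle, and to $3-\frac12\deg x$ over all corners at $x$. Hence
\[
\sum_x\tau_x=3\,\#\{\text{colloids}\}-\#\{\text{pairs of neighbours}\}.
\]
An interior colloid has $\tau_x=0$. Any other colloid is isolated, or has a corner of angle at least $\pi$, or has a virtual edge at itself or at a neighbour.

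Finally, set
\[
e^0_x=J\tau_x+\Big(\mu(r_x)-3J-\sum_{y\text{ neighbour of }x}\pi_{xy}(B_{xy}-J)\Big).
\]
Here $\pi_{xy}=1$ and $\pi_{yx}=0$ if $r_y=1\ne r_x$, and $\pi_{xy}=\frac12$ for the other pairs. For $r_x\neq1$ the bracket is at least $1$, if $\Gamma$ is large. For $r_x=1$ it is non-negative, and it vanishes exactly when $x$ touches six unit colloids and these pairs are dressed. The brackets and the $e^0$ of the small discs take finitely many values, which do not depend on $b$. Properties (i)--(iv) follow.
\end{proof}

\section{High activity of the bath: towards phase coexistence}\label{sec:coex}

This section proves Theorem~\ref{main}. As in Pirogov--Sinai theory, and in particular in Zahradn\'ik's version~\cite{Za}, we separate large contours from small ones. We then remove the large ones by a surgery, and estimate its effect with entropy inequalities. The proof has four steps.

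Given $\theta$, take $T$ from Lemma~\ref{junction}, larger than the range of $e_x$ and than $10a_+$. Choose $W\in\nu\Z$ and $J$, both at least $T/\theta^2$. Let $H$ be a large multiple of $W$.

The \emph{blocks} are the squares of the grid of mesh $H$. We identify them with $\Z^2$ and use the sup-distance between them, so that adjacency includes diagonals. For a set $A$ of blocks, $A^+$ is its $1$-neighbourhood. We write $\omega_A$ for the discs centred in $A$, and $e(\omega;A)$ for the sum of their $e_x$. Stationarity refers to translations of the blocks.

\step1{The variational principle.}

Let $\Ent$ be the entropy $-\mathbb E\log(\text{density})$ of a random finite configuration with respect to $\sum_n\frac1{n!}dx_1\cdots dx_n$. It is subadditive, decreases under conditioning, and is at most $C_H$ per block. Let $h(Q)$ be the entropy per block of a stationary law $Q$. The chain rule in lexicographic order gives, for every finite $A$,
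\begin{equation}\label{lex}
\Ent(\omega_A)\ge h(Q)\,\#A\qquad\text{if }\omega\sim Q .
\end{equation}

We \emph{shake} a disc by moving it, independently of everything else, to a uniform point within distance $b^3$. We shall use the following bound:
\begin{equation}\label{edit}
\text{\emph{deleting discs and adding shaken discs in $k$ given blocks lowers $\Ent$ by at most $o(\beta)k$.}}
\end{equation}
Indeed, the deleted discs have entropy at most $C_Hk$. There are at most $C_Hk$ new discs, and each has conditional entropy $\log(\pi b^6)$. Forgetting which discs are new, and their order within each block, costs at most $C_Hk$.

For a stationary law $Q$ on admissible configurations, define
\[
f(Q)=h(Q)+\mathbb E_Q\Big[-\beta e(\omega;B)+\beta sN(\omega_B)+\sum_{\square\subset B}R_\square(\omega)\Big],\qquad \Phi(s)=\sup_Qf(Q),
\]
where $B$ is one block. Then $H^2p(\mathbf z(s))-\Phi(s)$ does not depend on $s$. This is the usual variational principle, applied to the weight of Proposition~\ref{bath}. One inequality is Jensen's. The other follows by \emph{periodisation}: place independent copies of a law in a periodic array of large boxes separated by empty corridors, and average over shifts.

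In the topology of local convergence, $h$ is affine and has compact superlevel sets~\cite[Chapter 15]{Ge}, and the rest of $f$ is continuous. Hence maximisers exist. By taking limits from either side of $s$, each one-sided derivative of $\Phi$ equals $\beta\mathbb E_PN(\omega_B)$ for some maximiser $P$. These maximisers form a compact face, so $P$ can be chosen ergodic.

Let $\xi_0$ be the empty configuration. Let $\xi_1$ be a fixed crystal of unit colloids with all pairs dressed, whose centres are then dilated by $1+b^2$. After shaking it is admissible, and $e_x=o(1)$ for all its discs. Unit discs have number density at most $1/\sqrt{12}$, and $e_x\ge0$. Therefore
\begin{equation}\label{limit}
\Phi(s)=\beta H^2\max(s,0)/\sqrt{12}+o(\beta).
\end{equation}
From now on $s=s(b)\to0$. Then $\Phi(s)=o(\beta)$, and every maximiser $P$ satisfies
\begin{equation}\label{cold}
\mathbb E_P\,e(\omega;B)=o(1).
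\end{equation}

\step2{Good blocks and surgery.}

A block is \emph{hot} if $e(\omega;B)>\theta JH$. It is \emph{bad} if there is a hot block within distance $2$, and \emph{good} otherwise. Let $\cU$ be the union of the closed triangles of the neighbour graph. The edges of $\partial\cU$ end at colloids which are not interior. By Proposition~\ref{local}(ii), if $B$ is good, then $\partial\cU$ has length at most $C\theta H$ in $\{B\}^+$. By the isoperimetric inequality in a square, either $\cU$ or its complement has area at most $C\theta^2H^2$ in $\{B\}^+$. We say that $B$ has \emph{type} $0$ in the first case and type $1$ in the second. Adjacent good blocks have the same type.

The next lemma is where the choice of the radii pays off: the surgery costs $C\theta^2JH$ per block, while a hot block carries $\theta JH$.

\begin{lemma}\label{surgery}
Let $H$ be large and $b$ small. Let $A$ be a finite set of blocks and $i\in\{0,1\}$. By deleting discs and adding shaken discs outside $A$, any admissible $\omega$ can be turned into an admissible $\widehat\omega$ with the following properties. Beyond Euclidean distance $H/2$ from $A$ it is a shaken copy of $\xi_i$, and
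\[
e(\widehat\omega;A^+)\le e(\omega;A^+)+C\theta^2JH\,\#(A^+\setminus A)+C_H\,\#\{B\in A^+\setminus A\text{ not of type $i$ in }\omega\}.
\]
\end{lemma}

We postpone its proof to the end of the section.

\step3{An ergodic maximiser does not mix the two types.}

\begin{proposition}\label{gapprop}
Let $\theta$ be small. For small $b$, under any ergodic maximiser $P$, one of the two types has frequency less than $2\theta$.
\end{proposition}

\begin{proof}
Suppose that both frequencies are at least $2\theta$. Choose $\eta\in(0,1)$ with $C_H\eta\le1$, where $C_H$ is the constant of Lemma~\ref{surgery}. Choose $M$ such that $\sum_{j\ge0}(2j+1)^2e^{-M(j+1)}\le\eta\theta/2$.

\smallskip\noindent(i) \emph{Choice of the large contours.} A \emph{contour} is a connected component of the set of bad blocks. The \emph{hull} of a finite contour is the complement of the infinite component of its complement. The blocks outside the hull and adjacent to it form a connected set. This follows from \cite[Lemma 2]{Ti}, because triangles generate the cycles of our adjacency graph. These blocks are good. A path between two blocks outside the hull can thus be diverted around the contour through good blocks.

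Let $q_\ell$ be the probability that a given block lies in a contour of diameter at least $\ell$. A given block lies in the hull of a contour of diameter $j$ with probability at most $(2j+1)^2q_j$. Suppose that $q_\ell<e^{-M(\ell+1)}$ for all $\ell\ge0$. Then all contours are finite, and their hulls have density at most $\eta\theta/2$. By diverting paths, we see that all blocks outside the hulls have the same type. This type is deterministic by ergodicity, which contradicts our assumption.

Hence there is a smallest $\ell$ with $q:=q_\ell\ge e^{-M(\ell+1)}$. By \eqref{cold}, $q=o(1)$. Let $\cS$ be the union of the contours of diameter at least $\ell$, and call the other contours \emph{small}. The small hulls have density at most $\eta\theta/2$. In each component of $\Z^2\setminus\cS$, all blocks outside the small hulls have the same type, which we call the \emph{colour} of the component.

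A block adjacent to $\cS$ and outside it is good. It lies in no small hull, since such a hull cannot contain a contour of larger diameter. So its type is its colour. The frequencies $w_0,w_1$ of the colours satisfy
\[
w_0+w_1+q=1,\qquad w_0,w_1\ge\theta .
\]

Let $V$ be a box of $n\times n$ blocks. Let $S$ be the union of $\cS\cap V$ and of the boundary ring of $V$, and let $\chi$ denote $S$ together with the colours on $V\setminus S$. For large $n$, every component of $S$ has more than $\ell$ blocks. There are at most $C^k$ connected sets of $k$ blocks through a given block, and at most $C^{\#S}$ colourings for a given $S$. Hence
\[
\sum_\chi e^{-(M+C)\#S}\le\exp\big(n^2e^{-M(\ell+1)}\big)\le e^{qn^2}.
\]
By Jensen's inequality, the Shannon entropy of $\chi$ is at most $(M+C)qn^2+O(n)$. Here and below, the terms $O(n)$ may depend on everything except $n$.

\smallskip\noindent(ii) \emph{Two competitors.} Let $\Phi_i\le\Phi(s)$ be the supremum of $f$ over the stationary laws under which type $i$ has frequency at least $1-\eta$. It is finite, as a periodisation of the shaken $\xi_i$ shows. Take such a law $Q_i$ with $f(Q_i)$ finite. Let $\omega\sim P$ and $\omega^i\sim Q_i$ be independent.

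Let $A_i$ be the set of blocks of $V$ with colour $i$ at distance at least $2$ from $S$. The sets $A_0^+$ and $A_1^+$ are disjoint, are not adjacent, and avoid $S$. We build a configuration $X_i$ in $V$ as follows. On $A_i^+$ we apply Lemma~\ref{surgery} to $\omega$, and on $A_{1-i}^+$ we apply it to $\omega^i$, both times with the index $i$. Elsewhere we put a shaken copy of $\xi_i$.

The expected fraction of blocks of $X_i$ which are not of type $i$ is at most
\[
\eta\theta/2+\eta w_{1-i}+Cq+O(1/n).
\]
Since $w_{1-i}\le1-\theta$, this is less than $\eta$ for small $b$ and large $n$. The periodisation $P_i$ of $X_i$ therefore satisfies $f(P_i)\le\Phi_i$.

\smallskip\noindent(iii) \emph{Comparison.} The blocks of $V$ outside $A_0\cup A_1$ lie in $S^+$, so their expected number is at most $Cqn^2+O(n)$. By subadditivity and (i),
\[
h(P)n^2\le\Ent(\omega_{A_0^+}\mid\chi)+\Ent(\omega_{A_1^+}\mid\chi)+o(\beta)qn^2+O(n).
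\]
Since $\omega^i$ is independent of $\omega$, \eqref{lex} and \eqref{edit} give
\[
\Ent(X_i)\ge\Ent(X_i\mid\chi)\ge\Ent(\omega_{A_i^+}\mid\chi)+w_{1-i}h(Q_i)n^2-o(\beta)qn^2-O(n).
\]

We turn to the energy. Apart from $O(n)$ of them, the blocks of $A_i^+\setminus A_i$ have type $i$ in $\omega$. Given $\chi$, a block fails to have type $i$ in $\omega^i$ with probability at most $\eta$. The hot blocks of $\cS$ have density at least $q/25$, and none of them lies in $A_0^+\cup A_1^+$. Lemma~\ref{surgery} thus gives
\begin{multline*}
\frac1{n^2}\sum_{i=0,1}\mathbb E\,e(X_i;V)\le\mathbb E_P\,e(\omega;B)+\sum_{i=0,1}w_{1-i}\,\mathbb E_{Q_i}e(\omega;B)\\
-q\Big(\frac{\theta JH}{25}-C\theta^2JH-C\Big)+O(1/n).
\end{multline*}
The last bracket is at least $2$ if $\theta$ is small and $H$ is large.

The other terms of $f$ are $o(\beta)$ per block. By Proposition~\ref{bath}, the surgery changes them at a block of $A_0\cup A_1$ by at most $o(\beta)e^{-D}$, where $D$ is its distance to $S$. The total error is $o(\beta)qn^2+O(n)$ in expectation.

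We add these estimates and let $n\to\infty$. For small $b$ we obtain
\[
\Phi_0+\Phi_1\ge f(P)+w_1f(Q_0)+w_0f(Q_1)+\beta q .
\]
The terms $o(\beta)$ did not depend on $Q_i$, so we may let $f(Q_i)\to\Phi_i$. Since $f(P)=\Phi(s)$,
\[
\Phi(s)+\beta q\le(1-w_1)\Phi_0+(1-w_0)\Phi_1\le(1+q)\Phi(s).
\]
As $q>0$, this gives $\Phi(s)\ge\beta$, which contradicts $\Phi(s)=o(\beta)$.
\end{proof}

\step4{The density jumps.}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $P$ be an ergodic maximiser. By \eqref{cold} and Proposition~\ref{gapprop}, the area fraction of $\cU$ is within $C\theta$ of $0$ or of $1$. By \eqref{cold} and Proposition~\ref{local}(i), the imperfect discs have density $o(1)$. A perfect colloid is surrounded by six triangles of area $\sqrt3+o(1)$. So the number density of unit discs is within $C\theta$ of $0$ or of $1/\sqrt{12}$.

By \eqref{limit} and convexity, there is a point $s(b)\to0$ at which $\beta H^2/(2\sqrt{12})$ is a subgradient of $\Phi$. Both one-sided derivatives at this point are attained by ergodic maximisers. Therefore, for small $b$, at the activities $\mathbf z(s(b))$,
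\[
\frac{\partial^-p}{\partial\log z_1}\le C\theta,\qquad\frac{\partial^+p}{\partial\log z_1}\ge\frac1{\sqrt{12}}-C\theta .
\]

It remains to pass to Gibbs measures of the full mixture, which is standard. The pressure does not depend on the boundary condition. By Chernoff's bound, at a point of differentiability every translation-invariant Gibbs measure has density of unit discs $\partial p/\partial\log z_1$. Let such points approach $z_1(s(b))$ from the left and from the right. Local limits of the corresponding measures are translation-invariant Gibbs measures, and their densities are the two one-sided derivatives. We conclude by taking $\theta$ small in terms of $\eps$.
\end{proof}

We now give the postponed proof. The cut is chosen by De Giorgi's slicing argument.

\begin{proof}[Proof of Lemma~\ref{surgery}]
For $1\le k\le H/(4W)$, let $O_k$ be the neighbourhood of $A$ of width $kW$ in the sup-norm. Its boundary lies in $A^+\setminus A$. It is made of \emph{sides} of the grid of mesh $W$, at most $CH/W$ per block.

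Call a side \emph{calm} if all discs within distance $3W$ of it are perfect. By Proposition~\ref{local}(iii), within distance $2W$ of a calm side there are two possibilities. Either $\omega$ is empty, or it consists of unit colloids within $o(1)$ of the sites of a crystal, with their dressings. Call a calm side \emph{right} if the first case holds and $i=0$, or the second holds and $i=1$. Call it \emph{wrong} otherwise.

A block of type $i$ contains at most $C_JH$ sides which are not calm, by Proposition~\ref{local}(i). It contains at most $C\theta^2H^2/W^2$ wrong sides, by the definition of the type. Put $m=\#(A^+\setminus A)$. By averaging over $k$, we find $O=O_k$ whose boundary has, in the blocks of type $i$, at most $C_Jm$ sides which are not calm and at most $C\theta^2mH/W$ wrong sides.

We keep the discs of $\omega$ centred in $O$ and delete the others, with one exception: a dressing is kept exactly when both its colloids are kept. For $i=0$ we add nothing.

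For $i=1$, erect on each right side a rectangle outside $O$, of height $4T$, which stops at distance $10T$ from both ends of the side. These rectangles are disjoint. Fill each of them with the junction of Lemma~\ref{junction}, centred on its middle line, between the local crystal of $\omega$ and a crystal within $o(1)$ of the colloids of $\xi_1$. Next to $O$, the new colloids of radius $1-\delta$ take the places of the deleted ones. Outside the rectangles, add the colloids of $\xi_1$, except those within $3a_+$ of $O$ or of a short edge of a rectangle.

Each pair of neighbours which involves a new colloid is either a pair of $\xi_1$ or has gap at least $\delta/2$. If its gap is at most $\lambda$, we dress it: we contract the two centres by the factor $1+b^2$, take the dressing with exact tangencies, and dilate back. Finally we shake all new discs. The result is admissible, and each new contact contributes $o(1)$ to $e^1$.

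Away from $\partial O$, the kept discs have unchanged $e_x$, and the discs in the bulk of $\xi_1$ are perfect. Proposition~\ref{local}(i) and (iv) bound the remaining $e^0$ as follows.
\begin{itemize}
\item A right side contributes at most $CTW+CJ(\theta^2W+T)$. The first term accounts for the regular colloids in and around its rectangle. The second accounts for the irregular ones, including those near the ends of the side. By the choice of $W$ and $J$, the sum is at most $C\theta^2JW$.
\item A wrong side contributes at most $CJW$.
\item Any other side contributes at most $C_J$.
\end{itemize}
The sides in blocks of type $i$ therefore contribute at most $(C\theta^2JH+C_J)m$, which is at most $C\theta^2JHm$ for large $H$. The sides in any other block contribute at most $C_H$ in total. This proves the lemma.
\end{proof}

\end{document}
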